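\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathcal B}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\nleq}{\nleqslant}
\DeclareMathOperator{\Lat}{Lat}

\title{On attainable lattices of invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every finite lattice with more than one element is
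isomorphic to the lattice of all invariant subspaces of a quasinilpotent
operator on $\ell_2$. The same holds for every non-trivial complete
lattice whose interval topology is metrizable. In particular, the order
types of unicellular operators on $\ell_2$ are exactly those of the
compact subsets of the real line with at least two points.
\end{abstract}
\maketitle

\section{Introduction}

This note concerns the Attainable Lattice Problem. A lattice is called
\emph{attainable} if it is isomorphic to the lattice $\Lat T$ of all
closed invariant subspaces of a bounded operator $T$ on a separable
Hilbert space, and the problem is to decide which lattices are
attainable; see \cite{Rosenthal} and \cite[Chapters 4 and 10]{RR}. The
finite lattices attained by matrices are the products of chains
\cite{BF}. In infinite dimensions much of the work has been on
unicellular operators, that is, those for which $\Lat T$ is a chain. The
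Volterra operator gives $[0,1]$, and Donoghue's shift \cite{Donoghue}
gives $\omega+1$. Further order types were found by Harrison and
Longstaff \cite{HL} and by Domar \cite{Domar}, and Barr\'{\i}a and
Davidson \cite{BD} obtained many more by attaching countable ordinals and
their reverses to the known ones.

If an operator on an infinite-dimensional space has a finite lattice,
then one of its infinite-dimensional subquotients has no non-trivial
invariant subspace. Operators of the latter kind have been known on
Banach spaces since the work of Enflo \cite{Enflo} and Read \cite{Read},
but on Hilbert space the first one was constructed only in December 2026,
by Claude (Anthropic) \cite{Claude}. An account of that construction is
given by Badea \cite{Badea}, who also produces a quasinilpotent operator
whose lattice is the four-element Boolean algebra. To our knowledge, no
finite lattice other than a product of chains has been shown to be
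attainable, and the attainable chains have not been determined.

We settle both cases. We prove that a non-trivial complete lattice is
attained by a quasinilpotent operator on $\ell_2$, real or complex,
whenever its interval topology is metrizable (Theorem~\ref{T:main}). This
covers every finite lattice, modular or not. It also shows that a chain
is attainable if and only if it is order isomorphic to a non-empty
compact set of reals.

One ingredient of our proof is a diagonal rescaling, in the spirit of
Schlumprecht and Troitsky \cite{ST}.
They conjugated Read's operator by a diagonal operator $D$ with unbounded
inverse. This keeps the algebraic relations between the vectors of an
orbit but changes the geometry, and a convergent series of corrections
then gives an invariant subspace which stays away from a chosen vector.
Thus a \emph{quasi-affine transform} $S$ of an operator $T_0$ without
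invariant subspaces (meaning that $CS=T_0C$ for an injective $C$ with
dense range) may have one. This phenomenon cannot be avoided in our
problem. Indeed, suppose that $\Lat T$ is a pentagon, with non-trivial
elements $M_1\subset M_2$ and $M_3$. Then $T|_{M_2}$ is a quasi-affine
transform of the operator induced on $H/M_3$, and only the first of the
two has a non-trivial invariant subspace. In the first part of the note
we encode the given lattice in two commuting nilpotent matrices, and
conjugate them by a diagonal matrix so that the encoding becomes a small
perturbation of a given operator. In the second part we iterate this step
and sum the corrections.

The second ingredient comes from \cite{Claude}, which we follow in the
presentation of \cite[Section 2]{Badea}. From there we take the tower of
nilpotent matrices with two distinguished copies of each space inside the
next one, the form of conditions (d) and (e) in
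Proposition~\ref{P:step}, the device for merging two commuting matrices
into one, and the averaging argument in Lemma~\ref{L:key}. The matrices in
those towers are single Jordan cells, whose invariant subspaces form a
chain. What is new here is the encoding of a lattice, the use of the
diagonal rescaling to build the tower from arbitrary nilpotent matrices,
and the control of the subspaces in the limit. We prove everything we need
from these sources.

Our condition on the lattice is not necessary, as the identity on a
two-dimensional space shows. So the general problem remains open, and the
following case of it seems to be the next one to consider.

\begin{question}
Is every countable complete lattice attainable?
\end{question}

We use the following notation. The scalar field $\K$ is $\mathbb R$ or
$\mathbb C$, and $p_W$ is the orthogonal projection onto a subspace $W$.
Throughout, $L$ is a complete lattice with least element $0$ and greatest
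element $1\neq0$. For $U\subseteq L$ we write $\up U$ (respectively,
$\dn U$) for the set of elements lying above (respectively, below) some
element of $U$. The \emph{interval topology} of $L$ is the weakest
topology in which all the sets $\up u$ and $\dn u$, $u\in L$, are closed.

\section{A lattice can be encoded in a small perturbation}\label{S:step}

We first describe the finite-dimensional objects from which the operator
will be built.

\begin{defin}\label{D:system}
A \emph{system} consists of a finite-dimensional Hilbert space $K$, a
basis of $K$ (not necessarily orthogonal), a nilpotent operator $t$ on
$K$, and $t$-invariant subspaces $(M_u)_{u\in L}$ such that
\begin{enumerate}
\item[a)] every $M_u$ is a \emph{coordinate subspace}, that is, it is
spanned by a subset of the basis;
\item[b)] $M_u\subseteq M_v$ whenever $u\leq v$;
\item[c)] $M_0=\{0\}$, $M_1=K$, and $M_u\neq\{0\}$ for $u\neq0$.
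\end{enumerate}
\end{defin}

The map $u\mapsto M_u$ takes only finitely many values, and it need not
preserve joins or meets. Given a finite set $F$ with
$\{0,1\}\subseteq F\subseteq L$, put
\begin{equation}\label{E:hull}
M_u^-=\sum_{a\in F,\ a\leq u}M_a,\qquad
M_u^+=\bigcap_{b\in F,\ b\geq u}M_b .
\end{equation}
Then $M_u^-\subseteq M_u\subseteq M_u^+$, with equality when $u\in F$.

Let $\B(t)$ be the closed unit ball of the algebra of all $q(t)$, where
$q$ is a polynomial with $q(0)=0$. For $A$ in this algebra choose such a
polynomial $q_A$, depending linearly on $A$, with $q_A(t)=A$. The
polynomials $q_A$, $A\in\B(t)$, form a compact subset of a
finite-dimensional space.

\begin{prop}\label{P:step}
Let $(K,t,(M_u))$ be a system, let $F$ be as above, and let $\tau>0$.
There are a system $(K',t',(M'_u))$ on an orthogonal sum
$K'=K\oplus J\oplus K$ and a number $\mu>0$ with the following
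properties, where $\pi(k,j,l)=k$ and $\iota l=(0,0,l)$.
\begin{enumerate}
\item[a)] $\norm{t'-t\oplus0\oplus t}\leq\tau$.
\item[b)] $\pi M'_u=M_u^-$ and $\iota^{-1}M'_u=M_u^+$ for every $u\in L$.
If $a\in F$ and $a\nleq u$, then $M'_a\not\subseteq M'_u$.
\item[c)] For every coordinate subspace $W$ of $K'$ there is a subspace
$W_0$ of $J$ with
$\norm{p_W-p_{\pi W}\oplus p_{W_0}\oplus p_{\iota^{-1}W}}\leq\tau$.
\item[d)] For all $A_-,A_+\in\B(t)$ there is $A\in\B(t')$ with
$\norm{A-A_-\oplus0\oplus A_+}\leq\tau$.
\item[e)] If $v,w\in K'$ have norm at most $2$ and
\begin{equation}\label{E:far}
\norm{(I-p_{M_u})\pi v}+\norm{p_{M_u}\iota^*w}\geq\tau
\quad\text{for every }u\in L,
\end{equation}
then $\ip{Av}{w}$ is real and at least $\mu$ for some $A\in\B(t')$.
\end{enumerate}
\end{prop}

We begin with a purely algebraic model, which has two commuting operators
in place of $t'$. Fix $d\geq1$ with $t^d=0$ and form the external direct
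sums
$$G=\bigoplus_{a\in F}M_a,\qquad C=\bigoplus_{b\in F}K/M_b .$$
Choose bases $(e_r)$ of $G$ and $(f_s)$ of $C$ consisting of vectors from
the summands, and let $a(r)$ and $b(s)$ be the indices of the summands
containing $e_r$ and $f_s$. Let $(r_1,s_1),\dots,(r_\nu,s_\nu)$ be the
list of all pairs $(r,s)$ with $a(r)\nleq b(s)$. Put
$$m=2d(\nu+1),\qquad \Lambda=\K[x,y]/(x^m,y^m),\qquad
\theta_k=x^{2dk}y^{2d(\nu-k)}\quad(1\leq k\leq\nu).$$
The monomials $\theta_k$ will keep the $\nu$ pairs from interfering with
one another. This is in the spirit of Gelfand and Ponomarev \cite{GP}, who
encoded several operators in two commuting ones.

The vector space $E=\Lambda\otimes(G\oplus C)$ has the basis
$x^iy^je_r$, $x^iy^jf_s$, where $0\leq i,j<m$. Let $X$ be multiplication
by $x$. Let $Y$ act on this basis as multiplication by $y$, except that
$$Y(x^iy^{m-1}e_r)=x^i\sum_{k\colon r_k=r}\theta_kf_{s_k}.$$
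Then $X$ and $Y$ commute and are nilpotent. For $v_r\in\Lambda$ and
$c\in\Lambda\otimes C$ we have
\begin{equation}\label{E:Ym}
Y^m\Bigl(\sum_rv_re_r+c\Bigr)=\sum_{k=1}^\nu\theta_kv_{r_k}f_{s_k}.
\end{equation}

For $u\in L$ let $E_u$ be spanned by the vectors $x^iy^je_r$ with
$a(r)\leq u$ and the vectors $x^iy^jf_s$ with $u\nleq b(s)$. If
$a(r_k)\leq u$, then $u\nleq b(s_k)$. Hence $E_u$ is invariant under $X$
and $Y$. The family $(E_u)$ is increasing, $E_0=\{0\}$, and $E_1=E$. If
$u\neq0$, then $E_u$ contains the vectors $f_s$ with $b(s)=0$, so
$E_u\neq\{0\}$. If $a\in F$ and $a\nleq u$, then $M_a\neq\{0\}$, and any
$e_r$ with $a(r)=a$ lies in $E_a\setminus E_u$.

Define $\pi\colon E\to K$ by $\pi(x^ie_r)=t^ie_r$, where on the right
$e_r$ is regarded as a vector of $M_{a(r)}\subseteq K$, and by $\pi=0$ on
all other basis vectors. Let $\kappa\colon K\to C$ be given by the
quotient maps, and define $\iota\colon K\to E$ by
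$$\iota l=\sum_{i+j<d}x^{m-1-i}y^{m-1-j}\,\kappa(t^{i+j}l).$$
Since $1\in F$, the map $\pi$ is onto, and since $0\in F$, the map $\iota$
is one-to-one. It follows directly from the definitions that
\begin{equation}\label{E:inter}
\pi X=t\pi,\qquad\pi Y=0,\qquad X\iota=Y\iota=\iota t,\qquad\pi\iota=0.
\end{equation}
Moreover, $\iota l\in E_u$ exactly when $l\in M_b$ for all $b\in F$ with
$b\geq u$. Thus
\begin{equation}\label{E:ends}
\pi E_u=M_u^-,\qquad\iota^{-1}E_u=M_u^+ .
\end{equation}

The next lemma is where the joins of $L$ enter.

\begin{lem}\label{L:alg}
Let $v\in E$ and let $\varphi$ be a linear functional on $E$. Suppose that
$\varphi(q(X,Y)v)=0$ for every polynomial $q$ with $q(0,0)=0$. Then there
is $u\in L$ such that $\pi v\in M_u$ and $\varphi$ vanishes on
$\iota M_u$.
\end{lem}

\begin{proof}
For $\lambda\in\Lambda$ let $[\lambda]$ be the coefficient of
$x^{m-1}y^{m-1}$ in $\lambda$. The bilinear form $[\lambda\lambda']$ is
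non-degenerate, so there are $\varphi_s\in\Lambda$ with
$\varphi(\lambda f_s)=[\lambda\varphi_s]$ for all $\lambda$. Write
$v=\sum_rv_re_r+c$ as in \eqref{E:Ym}. Applying the hypothesis to all
multiples of $y^m$, we obtain
\begin{equation}\label{E:sum}
\sum_{k=1}^\nu\theta_kv_{r_k}\varphi_{s_k}=0\quad\text{in }\Lambda.
\end{equation}

Call an element of $\Lambda$ \emph{low} if it contains a monomial of total
degree less than $d$ with non-zero coefficient. Suppose that $v_{r_k}$ and
$\varphi_{s_k}$ are both low for some $k$. Multiplying their lowest
homogeneous parts, we see that $v_{r_k}\varphi_{s_k}$ contains a monomial
$x^iy^j$ with $i+j<2d$. The monomial $\theta_kx^iy^j$ is non-zero in
$\Lambda$. It is not divisible by $\theta_l$ for $l>k$, because of its
degree in $x$, nor for $l<k$, because of its degree in $y$. So it has a
non-zero coefficient in \eqref{E:sum}, which is impossible. Therefore
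$a(r)\leq b(s)$ whenever $v_r$ and $\varphi_s$ are both low.

Let $u=\sup\{a(r): v_r\text{ is low}\}$. As $t^d=0$, only the low $v_r$
contribute to $\pi v$, and so $\pi v\in M_u$. Now let $l\in M_u$. If
$\varphi_s$ is low, then $u\leq b(s)$. Hence $t^il\in M_{b(s)}$ for all
$i$, and the $f_s$-component of $\iota l$ is zero. If $\varphi_s$ is not
low, then $[x^{m-1-i}y^{m-1-j}\varphi_s]=0$ for $i+j<d$. Thus
$\varphi(\iota l)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:step}]
We first rescale the model and then merge $X$ and $Y$.

By \eqref{E:inter}, the subspaces $\iota K\subseteq\ker\pi$ are invariant
under $X$ and $Y$. Choose $j_1,\dots,j_\rho\in\ker\pi$ which form a basis
modulo $\iota K$ in which the two induced commuting nilpotent operators are
strictly lower triangular. Let $J$ be their span, and declare them
orthonormal. After choosing a linear right inverse of $\pi$, we may
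identify $E$ with the orthogonal sum $K'=K\oplus J\oplus K$ in such a way
that $\pi$ and $\iota$ become the maps in the statement.

Give weight $0$ to the first copy of $K$, weight $i$ to $j_i$, and weight
$\rho+1$ to the last copy of $K$. For $\delta>0$ let $D$ be the diagonal
operator which multiplies vectors of weight $i$ by $\delta^{-i}$. The
operators $X$ and $Y$ never lower the weight, and passing to $D^{-1}XD$
and $D^{-1}YD$ multiplies their blocks from weight $i$ to weight $i'$ by
$\delta^{i'-i}$. Hence, as $\delta\to0$,
\begin{equation}\label{E:limits}
D^{-1}XD\longrightarrow t\oplus0\oplus t,\qquad
D^{-1}YD\longrightarrow0\oplus0\oplus t .
\end{equation}

Next, let $W$ be a subspace of $E$, and let $W^{(i)}$ consist of the
vectors of $W$ having no components of weight less than $i$. Take a basis
of $W$ adapted to the chain $(W^{(i)})$. If a basis vector $w$ lies in
$W^{(i)}\setminus W^{(i+1)}$, then $\delta^{-i}D^{-1}w$ tends to the
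component of $w$ of weight $i$. These components are linearly independent,
and they span a subspace of the form $\pi W\oplus W_0\oplus\iota^{-1}W$.
So $p_{D^{-1}W}$ tends in norm to the projection onto this subspace. Note
also that $\pi D^{-1}W=\pi W$ and $\iota^{-1}D^{-1}W=\iota^{-1}W$.

We fix a small $\delta$, replace $X$ and $Y$ by $D^{-1}XD$ and
$D^{-1}YD$, and replace the basis of $E$ and the subspaces $E_u$ by their
images under $D^{-1}$. Since $\pi D=\pi$ and $D\iota$ is a multiple of
$\iota$, both \eqref{E:ends} and Lemma~\ref{L:alg} remain true. Put
$M'_u=E_u$. Then (b) holds. There are finitely many coordinate subspaces,
so for small $\delta$ we also have (c). By \eqref{E:limits} we may further
assume that
\begin{equation}\label{E:open}
\begin{gathered}
\norm{X-t\oplus0\oplus t}<\tau,\\
\max_{A_-,A_+\in\B(t)}
\norm{q_{A_-}(X-Y)+q_{A_+}(Y)-A_-\oplus0\oplus A_+}<\tau/2.
\end{gathered}
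\end{equation}

Let $\mathcal C$ be the compact set of all pairs $(v,w)$ satisfying the
hypotheses of (e). By Lemma~\ref{L:alg} with $\varphi=\ip{\cdot}{w}$, for
each pair in $\mathcal C$ there is a polynomial $q$ with $q(0,0)=0$ and
$\ip{q(X,Y)v}{w}\neq0$. By compactness there are finitely many such
polynomials $q_1,\dots,q_h$ and a number $\mu_0>0$ with
\begin{equation}\label{E:open2}
\max_i\,\abs{\ip{q_i(X,Y)v}{w}}\geq 2\mu_0
\quad\text{for all }(v,w)\in\mathcal C .
\end{equation}

It remains to merge $X$ and $Y$. Let $V$ be spanned by the basis vectors
$y^je_r$ and $y^jf_s$, so that $E=V\oplus XV\oplus\dots\oplus X^{m-1}V$
algebraically. For $v\in V$ write $Yv=\sum_{i<m}X^iY_iv$ with
$Y_iv\in V$. Arrange the $2m$ layers of $V$ in the order
$$G,\ yG,\ \dots,\ y^{m-1}G,\ C,\ yC,\ \dots,\ y^{m-1}C.$$
Each $Y_i$ maps every layer into the sum of the later ones, so any product
of $2m$ of the $Y_i$ is zero. For $\varepsilon>0$ define $S$ on $E$ by
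$$SX^iv=X^{i+1}v\quad(i<m-1),\qquad SX^{m-1}v=\varepsilon Yv
\qquad(v\in V).$$
Then $S^iv=X^iv$ for $i<m$, and
$$S^mv=\varepsilon Yv=\varepsilon\sum_{i<m}S^iY_iv\qquad(v\in V).$$
Applying the last identity $2m$ times shows that $S^{2m^2}$ vanishes on
$V$, and hence on $E$. Each $E_u$ is the sum of the spaces
$X^i(V\cap E_u)$ and is $Y$-invariant, so it is $S$-invariant. Thus
$(K',S,(M'_u))$ is a system.

As $\varepsilon\to0$ we have $S\to X$. Also
$\varepsilon^{-1}S^mX^iv=S^iYv\to X^iYv=YX^iv$ for $v\in V$ and $i<m$, so
$\varepsilon^{-1}S^m\to Y$. Therefore, for small $\varepsilon$, the
inequalities \eqref{E:open} hold for the pair $(S,\varepsilon^{-1}S^m)$ in
place of $(X,Y)$, and so does \eqref{E:open2} with $\mu_0$ in place of
$2\mu_0$. Put $t'=S$. Then (a) holds. Every polynomial without constant
term in this pair is a polynomial without constant term in $t'$. Dividing
the polynomial in \eqref{E:open} by $1+\tau/2$ gives (d). Dividing the
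operators $q_i(S,\varepsilon^{-1}S^m)$ by a common bound for their norms,
and multiplying by scalars of modulus one, gives (e).
\end{proof}

\section{A quasinilpotent operator with a prescribed lattice}

\begin{thm}\label{T:main}
Let $L$ be a complete lattice with more than one element whose interval
topology is metrizable. Then there is a quasinilpotent operator $T$ on
real or complex $\ell_2$ such that $\Lat T$ is isomorphic to $L$.
\end{thm}

We shall iterate Proposition~\ref{P:step} along an increasing sequence of
finite sets $F_n$. The subspaces with index $u$ will converge to an
invariant subspace $H_u$, and condition (e) will exclude all other
invariant subspaces. If $L$ is finite, one can take $F_n=L$ for all $n$;
then $M_u^-=M_u^+$, and the estimates on the gap between these two spaces
are not needed. In general we use the following lemma. Its argument is
standard in the theory of the interval topology, cf.\ \cite{Frink,GL}.

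\begin{lem}\label{L:lattice}
There are finite sets
$\{0,1\}\subseteq F_0\subseteq F_1\subseteq\dots\subseteq L$ such that
\begin{enumerate}
\item[a)] if $u\nleq v$, then there are $a,b\in\bigcup_nF_n$ with
$a\leq u$, $v\leq b$ and $a\nleq b$;
\item[b)] if $U,V\subseteq F_n$ and $\up U\cap\dn V=\emptyset$, then
$L=\up(F_{n+1}\setminus\dn V)\cup\dn(F_{n+1}\setminus\up U)$.
\end{enumerate}
\end{lem}

\begin{proof}
For an ultrafilter $\mathcal U$ on $L$ put $A=\{a:\up a\in\mathcal U\}$
and $B=\{b:\dn b\in\mathcal U\}$. Then $A$ is closed under finite joins,
$B$ is closed under finite meets, and $\sup A\leq\inf B$. A point between
$\sup A$ and $\inf B$ lies in every subbasic closed set belonging to
$\mathcal U$, so it is a limit of $\mathcal U$. Hence $L$ is compact and,
limits being unique, $\sup A=\inf B$.

Let $U$ and $V$ be finite sets with $\up U\cap\dn V=\emptyset$. We claim
that finitely many of the sets $\up a$, $a\notin\dn V$, and $\dn b$,
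$b\notin\up U$, cover $L$. Otherwise some ultrafilter contains none of
these sets, and for it $A\subseteq\dn V$ and $B\subseteq\up U$. Since $V$
is finite and $A$ is closed under finite joins, $A\subseteq\dn v$ for a
single $v\in V$. Similarly, $B\subseteq\up u$ for a single $u\in U$. Then
$u\leq\inf B=\sup A\leq v$, a contradiction. So, given $F_n$, every
sufficiently large finite set $F_{n+1}$ satisfies (b).

Being compact and metrizable, $L$ has a countable base. Hence there is a
countable set $Z\subseteq L$ such that the complements of finite unions of
the sets $\up z$ and $\dn z$, $z\in Z$, form a base. Let $u\in L$ and
$u'=\sup(Z\cap\dn u)$. If $u'\neq u$, then some basic neighbourhood of $u'$
misses $u$, so one of the sets $\up z$, $\dn z$ with $z\in Z$ contains $u$
but not $u'$. Both cases are impossible by the definition of $u'$. Thus
every element of $L$ is a supremum of elements of $Z$ and, by symmetry, an
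infimum of elements of $Z$. If $u\nleq v$, we can therefore choose
$a\in Z$ with $a\leq u$ and $a\nleq v$, and then $b\in Z$ with $v\leq b$
and $a\nleq b$. It remains to arrange that $\bigcup_nF_n\supseteq Z$.
\end{proof}

We now choose systems $(K_n,t_n,(M^n_u))$ and positive numbers $\tau_n$
and $\mu_n$. Write $d_n=\dim K_n$ and let $p_u^n$ be the projection onto
$M_u^n$. Start with $K_0=\K$, $t_0=0$, $M^0_u=K_0$ for $u\neq0$, and
$\tau_0=\mu_0=1$. Once the $n$-th system is defined, take
$0<\gamma_n\leq\mu_n/4$ so small that the following two conditions hold.
First,
\begin{equation}\label{E:g1}
2\gamma_n<\norm{(I-p^n_v)p^n_u}\quad\text{whenever }
M_u^n\not\subseteq M_v^n .
\end{equation}
Second, for any Hilbert space operators $R$ and $R'$ with
$\norm{R'}\leq\norm{t_n}$ and $\norm{R-R'}\leq\gamma_n$,
\begin{equation}\label{E:g2}
\norm{R^{d_n}-R'^{\,d_n}}\leq2^{-nd_n},\qquad
\norm{q_A(R)-q_A(R')}\leq2^{-n}\quad\text{for all }A\in\B(t_n).
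\end{equation}
Put $\tau_{n+1}=\min\{\gamma_n/2,\tau_n/4\}$. Proposition~\ref{P:step},
applied with $F_n$ and $\tau_{n+1}$, gives the next system and the number
$\mu_{n+1}$. Observe that
\begin{equation}\label{E:tau}
\tau_n\leq4^{-n},\qquad\sum_{i>n}\tau_i\leq\gamma_n .
\end{equation}

Identify $K_n$ with a subspace of $K_{n+1}$ through the isometry
$k\mapsto(k,0,k)/\sqrt2$. Let $H$ be the completion of $\bigcup_nK_n$, a
separable infinite-dimensional Hilbert space, and let $\Pi_n=p_{K_n}$. From
now on we also regard $p_u^n$ as an orthogonal projection in $H$. If $A$
is an operator on $K_n$, then $K_n$ reduces the operator $A\oplus0\oplus A$
on $K_{n+1}$, and the restriction is $A$. Repeating this extension, we
obtain an operator $\hat A$ on $H$ which extends $A$ and is reduced by
$K_n$. The map $A\mapsto\hat A$ is linear, multiplicative and isometric,
and $A\oplus0\oplus A$ has the same extension as $A$. By
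Proposition~\ref{P:step}(a), $\norm{\hat t_{n+1}-\hat t_n}\leq\tau_{n+1}$.

\begin{defin}
Let $T=\lim_n\hat t_n$, the limit being taken in norm.
\end{defin}

By \eqref{E:tau} and \eqref{E:g2},
\begin{equation}\label{E:transfer}
\norm{q_A(T)-\hat A}\leq2^{-n}\quad\text{for all }A\in\B(t_n),
\end{equation}
and $\norm{T^{d_n}}\leq2^{-nd_n}$. In particular, $T$ is quasinilpotent.

For $u\in L$ put $u_n^-=\sup(F_n\cap\dn u)$ and
$u_n^+=\inf(F_n\cap\up u)$. Then $u_n^-\leq u\leq u_n^+$, and for fixed
$n$ there are only finitely many pairs $(u_n^-,u_n^+)$.

\begin{prop}\label{P:proj}
The following statements hold.
\begin{enumerate}
\item[a)] There are orthogonal projections $P_u$ such that
$\sup_u\norm{(p^n_u-P_u)\xi}\to0$ for every $\xi\in H$. The range $H_u$ of
$P_u$ is $T$-invariant.
\item[b)] $H_u\subseteq H_v$ if and only if $u\leq v$.
\item[c)] $\sup_u\norm{(P_{u_n^+}-P_{u_n^-})\xi}\to0$ for every
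$\xi\in H$.
\item[d)] Every sequence in $\{P_u:u\in L\}$ has a subsequence converging
strongly to a member of this set.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $M_u^{n,\pm}$ be the spaces \eqref{E:hull} formed from the $n$-th
system and the set $F_n$, and let $p_u^{n,\pm}$ be the projections onto
them. For $\xi\in H$ put
$$g_n(\xi)=\sup_u\norm{(p_u^{n,+}-p_u^{n,-})\xi}^2
=\sup_u\bigl(\norm{p_u^{n,+}\xi}^2-\norm{p_u^{n,-}\xi}^2\bigr).$$
Fix $n$ and $u$, and consider the coordinate subspaces $W=M_u^{n+1,-}$ and
$W'=M_u^{n+1,+}$ of $K_{n+1}$. We claim that
\begin{equation}\label{E:three}
M_u^{n,-}\subseteq\pi W,\qquad\iota^{-1}W'\subseteq M_u^{n,+},\qquad
\pi W'\subseteq\iota^{-1}W .
\end{equation}
The first two inclusions follow from Proposition~\ref{P:step}(b) and
$F_n\subseteq F_{n+1}$. By the same part of that proposition, the third
will follow from
$$\bigcap_{b\in F_{n+1},\ b\geq u}M_b^{n,-}\subseteq
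\sum_{a\in F_{n+1},\ a\leq u}M_a^{n,+}.$$
Both sides are coordinate subspaces of $K_n$. Let $e$ be a basis vector in
the left side, and put $U=\{a\in F_n:e\in M_a^n\}$ and
$V=F_n\setminus U$. Then $\up U\cap\dn V=\emptyset$. Moreover,
$e\in M_b^{n,-}$ exactly when $b\in\up U$, and $e\in M_a^{n,+}$ exactly
when $a\notin\dn V$. By the choice of $e$, no $b\in F_{n+1}\setminus\up U$
lies above $u$. So Lemma~\ref{L:lattice}(b) gives
$a\in F_{n+1}\setminus\dn V$ with $a\leq u$, and $e\in M_a^{n,+}$. This
proves \eqref{E:three}.

Let $k\in K_n$. Proposition~\ref{P:step}(c) shows that the square of the
norm of the projection of $(k,0,k)/\sqrt2$ onto $W$ differs from
$\frac12(\norm{p_{\pi W}k}^2+\norm{p_{\iota^{-1}W}k}^2)$ by at most
$\tau_{n+1}\norm k^2$. The same is true for $W'$. Subtracting, and using
\eqref{E:three}, we get
$$g_{n+1}(k)\leq\tfrac12g_n(k)+2\tau_{n+1}\norm k^2 .$$
By \eqref{E:tau}, the sequence $2^ng_n(k)$ is bounded for each
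$k\in\bigcup_iK_i$. By density, $g_n(\xi)\to0$ for every $\xi\in H$.

Now apply Proposition~\ref{P:step}(b) and (c) to $M_u^{n+1}$. Since
$p_u^{n,-}\leq p_u^n\leq p_u^{n,+}$, we obtain
\begin{equation}\label{E:incr}
\norm{p_u^{n+1}k-p_u^nk}\leq\tau_{n+1}\norm k
+\norm{(p_u^{n,+}-p_u^{n,-})k}\qquad(k\in K_n).
\end{equation}
The right side is at most $\tau_{n+1}\norm k+g_n(k)^{1/2}$, which is
summable in $n$. Hence $p_u^nk$ converges uniformly in $u$, and by density
so does $p_u^n\xi$ for every $\xi\in H$. A strong limit of orthogonal
projections is an orthogonal projection. Passing to the limit in
$\hat t_np_u^n=p_u^n\hat t_np_u^n$ shows that $H_u$ is $T$-invariant.

\noindent
(b) If $u\leq v$, then $p_v^np_u^n=p_u^n$ for all $n$, so
$H_u\subseteq H_v$. For the converse, by Lemma~\ref{L:lattice}(a) it is
enough to show that $H_a\not\subseteq H_b$ when $a,b\in F_{n-1}$ and
$a\nleq b$. By Proposition~\ref{P:step}(b) and \eqref{E:g1}, there is a
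unit vector $k\in M_a^n$ with $\norm{k-p_b^nk}>2\gamma_n$. For $u=a$ and
$u=b$ the last term of \eqref{E:incr} vanishes at stage $n$ and at all
later stages. Therefore $\norm{P_ak-k}\leq\gamma_n$ and
$\norm{P_bk-p_b^nk}\leq\gamma_n$. It follows that
$\norm{(I-P_b)P_ak}>0$.

\noindent
(c) We have
$M_u^{n,-}\subseteq M^n_{u_n^-}\subseteq M^n_{u_n^+}\subseteq M_u^{n,+}$.
So the claim follows from (a) and $g_n(\xi)\to0$.

\noindent
(d) Let $(w(i))_i$ be a sequence in $L$. After passing to a subsequence, we
may assume that for every $n$ the pair $(w(i)_n^-,w(i)_n^+)$ is equal to a
fixed pair $(a_n,b_n)$ for all large $i$. Then $a_n\leq b_{n'}$ for all $n$
and $n'$. Put $u=\sup_na_n$. For fixed $n$ and large $i$, both $u$ and
$w(i)$ lie between $a_n$ and $b_n$, whence
$$\norm{(P_{w(i)}-P_u)\xi}\leq2\norm{(P_{b_n}-P_{a_n})\xi}.$$
By (c), the right side tends to zero as $n\to\infty$.
\end{proof}

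We come to the main lemma. The averaging in its proof is that of
\cite{Claude}; see \cite[Lemma 2.3]{Badea}.

\begin{lem}\label{L:key}
Let $\xi,\eta\in H$, and suppose that $\ip{T^i\xi}{\eta}=0$ for all
$i\geq1$. Then there is $u\in L$ with $\xi\in H_u$ and $\eta\perp H_u$.
\end{lem}

\begin{proof}
We may assume that $\norm\xi,\norm\eta\leq1$. Put
$$\epsilon_n=\max\{\norm{\xi-\Pi_n\xi},\norm{\eta-\Pi_n\eta}\}.$$
Fix $n$ with $\epsilon_n\leq1/2$, and then $N>n$ with
$2^{-N}+\epsilon_N^2<\mu_{n+1}/4$.

Choosing the first or the last summand at each step, we find in $K_N$ a
family of $2^{N-n-1}$ mutually orthogonal copies of $K_{n+1}$. We index
them by $\sigma$. Let $V_\sigma\colon K_N\to K_{n+1}$ take a vector to
$2^{(N-n-1)/2}$ times its component in the copy $\sigma$. Then
$V_\sigma k=k$ for $k\in K_{n+1}$, and for $z\in K_N$ the average of
$\norm{V_\sigma z}^2$ over $\sigma$ is at most $\norm z^2$. Put
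$v_\sigma=V_\sigma\Pi_N\xi$ and $w_\sigma=V_\sigma\Pi_N\eta$, and call
$\sigma$ \emph{good} if
$$\norm{v_\sigma-\Pi_n\xi}\leq2\epsilon_n\quad\text{and}\quad
\norm{w_\sigma-\Pi_n\eta}\leq2\epsilon_n .$$
By Chebyshev's inequality, each of these conditions fails for at most a
quarter of the indices. So at least half of the indices are good, and for
them $\norm{v_\sigma},\norm{w_\sigma}\leq2$.

Suppose that for every good $\sigma$ the pair $(v_\sigma,w_\sigma)$
satisfies \eqref{E:far} for the step from $K_n$ to $K_{n+1}$. Choose
$A_\sigma\in\B(t_{n+1})$ with
$\ip{A_\sigma v_\sigma}{w_\sigma}\geq\mu_{n+1}$ for good $\sigma$, and let
$A_\sigma=0$ for the other indices. Let $Q$ be the operator on $K_N$ which
acts as $A_\sigma$ on the copy $\sigma$, and as zero on the orthogonal
complement of all the copies. Then $\ip{Q\Pi_N\xi}{\Pi_N\eta}$ is the
average of the numbers $\ip{A_\sigma v_\sigma}{w_\sigma}$, so it is at
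least $\mu_{n+1}/2$.

If $N>n+1$, then $Q=Q_-\oplus0\oplus Q_+$, where $Q_\pm$ are operators of
the same form on $K_{N-1}$. Hence Proposition~\ref{P:step}(d) and
induction give $A\in\B(t_N)$ with
$$\norm{A-Q}\leq\sum_{n+1<i\leq N}\tau_i\leq\gamma_{n+1}\leq\mu_{n+1}/4 .$$
Since $K_N$ reduces $\hat A$ and $\norm{\hat A}\leq1$, the numbers
$\ip{\hat A\xi}{\eta}$ and $\ip{A\Pi_N\xi}{\Pi_N\eta}$ differ by at most
$\epsilon_N^2$. Together with \eqref{E:transfer} this gives
$$\abs{\ip{q_A(T)\xi}{\eta}}\geq
\frac{\mu_{n+1}}2-\frac{\mu_{n+1}}4-\epsilon_N^2-2^{-N}>0,$$
contrary to the hypothesis.

So \eqref{E:far} fails for some good $\sigma$ and some $u=u(n)$. On the
subspace $K_n$ of $K_{n+1}$, both $\pi$ and $\iota^*$ act as $1/\sqrt2$
times the identity. As $\sigma$ is good, it follows that
$$\norm{(I-p^n_{u(n)})\Pi_n\xi}+\norm{p^n_{u(n)}\Pi_n\eta}
\leq\sqrt2\,(\tau_{n+1}+4\epsilon_n).$$
Now let $n\to\infty$. By Proposition~\ref{P:proj}(a),
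$P_{u(n)}\xi\to\xi$ and $P_{u(n)}\eta\to0$. By
Proposition~\ref{P:proj}(d), there is $u$ with $P_u\xi=\xi$ and
$P_u\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition~\ref{P:proj}, $u\mapsto H_u$ is an order embedding of $L$
into $\Lat T$. We have to show that it is onto. Let $W\in\Lat T$. By
Lemma~\ref{L:key}, every pair in $W\times W^\perp$ belongs to
$H_u\times H_u^\perp$ for some $u$. Hence, for each $n$, the vector space
$W\times W^\perp$ is covered by the finitely many subspaces
$$H_{u_n^+}\times(H_{u_n^-})^\perp,\qquad u\in L .$$
A vector space over $\K$ is not a finite union of proper subspaces, so one
of these subspaces contains $W\times W^\perp$. In other words, there is a
pair $(a_n,b_n)$ of the form $(u_n^-,u_n^+)$ with
$H_{a_n}\subseteq W\subseteq H_{b_n}$. For every $\xi\in H$,
$$\norm{(p_W-P_{a_n})\xi}\leq\norm{(P_{b_n}-P_{a_n})\xi}\longrightarrow0$$
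by Proposition~\ref{P:proj}(c). By Proposition~\ref{P:proj}(d), $W=H_u$
for some $u\in L$.
\end{proof}

The interval topology of a finite lattice is discrete, so we obtain the
first result announced in the introduction.

\begin{cor}
Every finite lattice with more than one element is isomorphic to $\Lat T$
for a quasinilpotent operator $T$ on $\ell_2$.
\end{cor}

\begin{cor}
A chain is isomorphic to $\Lat T$ for some operator $T$ on $\ell_2$ if and
only if it is order isomorphic to a compact subset of $\mathbb R$ with at
least two points.
\end{cor}

\begin{proof}
A non-empty compact set of reals is a complete chain whose interval
topology is the usual one, so Theorem~\ref{T:main} applies. The converse
is well known. If $\Lat T$ is a chain and $(\xi_i)$ is an orthonormal
basis, then $W\mapsto\sum_i2^{-i}\norm{p_W\xi_i}^2$ is strictly increasing
on $\Lat T$. Since monotone nets of projections converge strongly, the
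image of this map contains the supremum and the infimum of each of its
non-empty subsets. Hence the image is compact.
\end{proof}

Finally, we return to quasi-affine transforms.

\begin{cor}
Let $L$ be as in Theorem~\ref{T:main}. There is a Hilbert space operator
without non-trivial invariant subspaces which has a quasi-affine transform
$S$, also acting on a Hilbert space, with $\Lat S$ isomorphic to $L$.
\end{cor}

\begin{proof}
Adjoin to $L$ a new greatest element $\infty$ and an element $c$ which is
comparable only with $0$ and $\infty$. We get a complete lattice $L'$. In
its interval topology the sets $L$, $\{c\}$ and $\{\infty\}$ are closed,
and $L$ keeps its own topology, so $L'$ is metrizable. Apply
Theorem~\ref{T:main} to $L'$. Let $S=T|_{H_1}$, where $1$ is still the
greatest element of $L$, and let $T_0$ be the operator induced by $T$ on
$H/H_c$. Then $\Lat S\cong L$ and $\Lat T_0$ is trivial. The quotient map
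$H_1\to H/H_c$ intertwines $S$ and $T_0$. It is one-to-one because
$1\wedge c=0$, and it has dense range because $1\vee c=\infty$.
\end{proof}

\begin{remark}
The interval topology of a product of complete lattices is the product of
the interval topologies. So Theorem~\ref{T:main} also applies to every
non-trivial countable product of finite lattices and compact sets of
reals.
\end{remark}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Badea} C.~Badea, \emph{Quasinilpotent and quasidiagonal operators
without invariant subspaces on real and complex Hilbert spaces},
arXiv:2612.11974.

\bibitem{BD} J.~Barr\'{\i}a and K.~R.~Davidson, \emph{Unicellular
operators}, Trans. Amer. Math. Soc. \textbf{284} (1984), 229--246.

\bibitem{BF} L.~Brickman and P.~A.~Fillmore, \emph{The invariant subspace
lattice of a linear transformation}, Canad. J. Math. \textbf{19} (1967),
810--822.

\bibitem{Claude} Claude (Anthropic), preprint and Lean formalization of a
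Hilbert space operator without non-trivial closed invariant subspaces,
December 2026; reference [4] of \cite{Badea}.

\bibitem{Domar} Y.~Domar, \emph{Translation invariant subspaces of weighted
$l^p$ and $L^p$ spaces}, Math. Scand. \textbf{49} (1981), 133--144.

\bibitem{Donoghue} W.~F.~Donoghue, \emph{The lattice of invariant subspaces
of a completely continuous quasi-nilpotent transformation}, Pacific J.
Math. \textbf{7} (1957), 1031--1035.

\bibitem{Enflo} P.~Enflo, \emph{On the invariant subspace problem for
Banach spaces}, Acta Math. \textbf{158} (1987), 213--313.

\bibitem{Frink} O.~Frink, \emph{Topology in lattices}, Trans. Amer. Math.
Soc. \textbf{51} (1942), 569--582.

\bibitem{GP} I.~M.~Gelfand and V.~A.~Ponomarev, \emph{Remarks on the
classification of a pair of commuting linear transformations in a
finite-dimensional space}, Funct. Anal. Appl. \textbf{3} (1969), 325--326.

\bibitem{GL} G.~Gierz and J.~D.~Lawson, \emph{Generalized continuous and
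hypercontinuous lattices}, Rocky Mountain J. Math. \textbf{11} (1981),
271--296.

\bibitem{HL} K.~J.~Harrison and W.~E.~Longstaff, \emph{An invariant
subspace lattice of order type $\omega+\omega+1$}, Proc. Amer. Math. Soc.
\textbf{79} (1980), 45--49.

\bibitem{RR} H.~Radjavi and P.~Rosenthal, \emph{Invariant subspaces},
Springer, 1973.

\bibitem{Read} C.~J.~Read, \emph{A solution to the invariant subspace
problem on the space $l_1$}, Bull. London Math. Soc. \textbf{17} (1985),
305--317.

\bibitem{Rosenthal} P.~Rosenthal, \emph{Examples of invariant subspace
lattices}, Duke Math. J. \textbf{37} (1970), 103--112.

\bibitem{ST} Th.~Schlumprecht and V.~G.~Troitsky, \emph{On quasi-affine
transforms of Read's operator}, Proc. Amer. Math. Soc. \textbf{131} (2003),
1405--1413.

\end{thebibliography}
}
\end{document}
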